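\documentclass[12pt,oneside]{amsart}
\usepackage[scale=0.72]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Balanced ellipsoids and bodies of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a body of constant width in $\R^n$ has at least $2^{-1/2}(8/9)^n$ times the volume of the ball of the same width. Since $8/9=0.8888\ldots$ cannot be replaced by anything larger than $0.8907\ldots$, this determines the exponential rate in the Blaschke--Lebesgue problem to within $0.002$. The proof rests on an exact formula for the integral of a log-concave function in terms of ellipsoids of dimension three.
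\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sec:intro}

More than a century ago, Lebesgue and Blaschke showed that the Reuleaux triangle has the least area among plane figures of a given constant width. In 1934, Bonnesen and Fenchel conjectured that the two Meissner solids play this role in space. Montejano and Rold\'an-Pensado \cite{MR} placed these solids in an infinite family, the Meissner polyhedra, which is dense among the $3$-dimensional bodies of constant width (see also \cite{Hy}). Recent lower bounds in dimension three are given in \cite{Ni,Ji}.

In high dimensions the main question is how fast the least volume decays. Let $B^n$ be the unit ball, and write $r_n^n\vol B^n$ for the least volume of a body of constant width $2$ in $\R^n$. In 1988, Schramm \cite{Sch} proved that
$$r_n\ge\sqrt{3+\tfrac2{n+1}}-1,$$
a bound which tends to $0.732\ldots$, and asked whether $r_n$ stays away from $1$. Arman, Bondarenko, Nazarov, Prymak and Radchenko \cite{ABNPR} showed that it does, by constructing bodies for which $r_n\le(n+1)^{1/n}\cdot0.89071\ldots$. We know of no published improvement of either constant, and \cite{HPS} describes the true asymptotic behavior as unknown and probably very hard to find.

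Our aim is to show that the bodies of \cite{ABNPR} are very nearly optimal on the exponential scale. We prove that $r_n^n\ge2^{-1/2}(8/9)^n$ for every $n$, so that
$$0.8888\ldots\le\liminf_{n\to\infty}r_n\le\limsup_{n\to\infty}r_n\le0.8907\ldots .$$
The gap between the two bounds thus drops from about $0.159$ to less than $0.002$. We do not close it, and we explain at the end of the paper where the argument stops.

The main tool is a general principle for comparing volumes. In geometric form, it says that a convex body $K\subset\R^n$ has at least the volume of a convex body $L$ whenever every ellipsoid of dimension at most three in $L$ can be translated into $K$. Sections \ref{sec:balanced}--\ref{sec:compare} prove this principle, first for functions and then for bodies. The diameter enters only in Section \ref{sec:ballpoly}.

Several ingredients have known origins. The operator $J$ below is the quaternionic Monge--Amp\`ere operator of Alesker \cite{Al}, written with Pauli matrices. Lemma \ref{lem:complex} is a case of the Duistermaat--Heckman formula \cite{DH}. The change of variables in Theorem \ref{thm:formula} resembles the Legendre transform construction of hyperk\"ahler metrics \cite{HKLR}. Lemma \ref{lem:moment} follows the linear programming method of Delsarte, Goethals and Seidel \cite{DGS}. We prove directly all that we need from these sources.

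Background on constant width can be found in \cite{MMO,CG}. The only property we use is that a body $K$ of constant width $2$ has diameter $2$ and equals $\bigcap_{y\in K}B(y,2)$, where $B(y,R)$ is the closed ball with center $y$ and radius $R$.

\section{Balanced ellipsoids}\label{sec:balanced}

In this section we attach to a convex function on $\R^n$ a rotation invariant convex function on $\R^{3n}$, and we establish two identities for it.

Call a function $F$ on a Euclidean space \emph{regular} if it is $C^\infty$ and $cI\le D^2F\le CI$ for some constants $c,C>0$. Let $\omega=(\omega_1,\omega_2,\omega_3)$ be a uniform random point of the unit sphere $S^2\subset\R^3$, and let $\E$ denote expectation. The indices $\alpha,\beta$ run over $1,2,3$ unless stated otherwise. For $a=(a_1,a_2,a_3)\in(\R^n)^3$ put $a\omega=\sum_\alpha\omega_\alpha a_\alpha$. Then $\omega\mapsto a\omega$ parametrizes an ellipsoid, possibly degenerate, and $\E\abs{a\omega}^2=\abs a^2/3$.

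Given a regular function $V$ on $\R^n$, define
$$\Psi_V(a)=\min_{X\in\R^n}\E\,V(X+a\omega).$$
The minimum is attained at a single point $X(a)$. We write $x(\omega)=X(a)+a\omega$ and call this ellipsoid \emph{balanced}, since it is the only translate satisfying
\begin{equation}\label{eq:balance}
\E\,\nabla V(x(\omega))=0.
\end{equation}
By the implicit function theorem, $X$ and $\Psi=\Psi_V$ are smooth. Both are \emph{invariant}, by which we mean unchanged under $a\mapsto aO$ for $O\in SO(3)$.

Put $Q(\omega)=D^2V(x(\omega))$, $Q_0=\E\,Q$ and $Q_\alpha=\E\,\omega_\alpha Q$. Write $\partial_{j\alpha}$ for the derivative in the $j$-th coordinate $a_{j\alpha}$ of $a_\alpha$, and $F_{\alpha\beta}$ for the $n\times n$ matrix $(\partial_{j\alpha}\partial_{k\beta}F)_{j,k}$. Differentiating \eqref{eq:balance} and the definition of $\Psi$, we get
\begin{equation}\label{eq:derivatives}
\frac{\partial X}{\partial a_\alpha}=-Q_0^{-1}Q_\alpha,\qquad
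\nabla_{a_\alpha}\Psi=\E\,\omega_\alpha\nabla V(x(\omega)),\qquad
\Psi_{\alpha\beta}=\E\,\omega_\alpha\omega_\beta Q-Q_\alpha Q_0^{-1}Q_\beta .
\end{equation}
The quadratic form $D^2\Psi$ takes at $b\in(\R^n)^3$ the value $\min_\xi\E\ip{Q(\xi+b\omega)}{\xi+b\omega}$. This lies between $c\abs b^2/3$ and $C\abs b^2/3$, so $\Psi$ is regular.

We shall use the matrices
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
which satisfy
\begin{equation}\label{eq:pauli}
\sigma_\alpha\sigma_\beta+\sigma_\beta\sigma_\alpha=2\delta_{\alpha\beta}I,\qquad
\sum_\alpha\sigma_\alpha\sigma_\beta\sigma_\alpha=-\sigma_\beta,\qquad
\sigma_\alpha\Omega=-\Omega\sigma_\alpha^{T}.
\end{equation}
For a smooth function $F$ on $(\R^n)^3$ set
$$\widehat F=F+\ip a{\nabla F},\qquad H(F)=\sum_{\alpha,\beta}\sigma_\alpha\sigma_\beta\otimes F_{\alpha\beta}.$$
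The matrix $H(F)$ is Hermitian of order $2n$. Its quadratic form at $(v_1,\dots,v_n)\in(\C^2)^n$ is $\sum\partial_{j\alpha}\partial_{k\beta}F\,(\sigma_\alpha v_j)^*(\sigma_\beta v_k)$. Hence $3cI\le H(F)\le3CI$ when $F$ is regular, and in that case we put
$$J(F)=\sqrt{\det H(F)}.$$

\begin{lemma}\label{lem:det}
We have
$$J(\Psi)=\frac{\det(Q_0-Q_3)}{\det Q_0}\,\det\Bigl(Q_0+Q_3-(Q_1+iQ_2)(Q_0-Q_3)^{-1}(Q_1-iQ_2)\Bigr).$$
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_\alpha\sigma_\alpha\otimes Q_\alpha$ and $Q^\pm=I\otimes Q_0\pm\Sigma$. The matrices $I\pm\sum_\alpha\omega_\alpha\sigma_\alpha$ are positive semidefinite and have mean $I$, so
$$Q^\pm=\E\Bigl(I\pm\sum_\alpha\omega_\alpha\sigma_\alpha\Bigr)\otimes Q(\omega)\ge cI.$$
By the last relation in \eqref{eq:pauli}, $Q^-$ is similar to the transpose of $Q^+$, and therefore $\det Q^-=\det Q^+$. By \eqref{eq:derivatives} and the first relation in \eqref{eq:pauli},
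$$H(\Psi)=I\otimes Q_0-\Sigma(I\otimes Q_0^{-1})\Sigma=Q^+(I\otimes Q_0^{-1})Q^- .$$
Thus $J(\Psi)=\det Q^+/\det Q_0$. Finally,
$$(Q^+)^T=\begin{pmatrix}Q_0+Q_3&Q_1+iQ_2\\Q_1-iQ_2&Q_0-Q_3\end{pmatrix},$$
and we take the Schur complement of the block $Q_0-Q_3\ge cI$.
\end{proof}

The second identity recovers the value of $V$ at the north pole of a balanced ellipsoid. Define
\begin{equation}\label{eq:xu}
x=X(a)+a_3,\qquad u_\alpha=\E\,\frac{\omega_\alpha}{1-\omega_3}\nabla V(x(\omega))\quad(\alpha=1,2).
\end{equation}
The weights $\omega_\alpha/(1-\omega_3)$ are integrable on $S^2$, so $u_1$ and $u_2$ are smooth functions of $a$.

\begin{lemma}\label{lem:pole}
We have $\widehat\Psi(a)=V(x)+\ip{u_1}{a_1}+\ip{u_2}{a_2}$.
\end{lemma}

\begin{proof}
Let $G(t)$ be the mean of $V(x(\omega))$ over the circle $\omega_3=t$. By Archimedes' theorem $\omega_3$ is uniform on $[-1,1]$, so
$$V(x)-\Psi(a)=G(1)-\frac12\int_{-1}^1G(t)\,dt=\frac12\int_{-1}^1(1+t)G'(t)\,dt.$$
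Along a meridian we have $d\omega/dt=(\nu-t\omega)/(1-t^2)$, where $\nu=(0,0,1)$. Therefore
$$V(x)-\Psi(a)=\E\Bigl\langle\nabla V(x(\omega)),\,a\,\frac{\nu-\omega_3\omega}{1-\omega_3}\Bigr\rangle .$$
Now
$$\frac{\nu-\omega_3\omega}{1-\omega_3}=\nu+\omega-\frac{(\omega_1,\omega_2,0)}{1-\omega_3}.$$
The first term contributes $0$ by \eqref{eq:balance}. The second contributes $\ip a{\nabla\Psi}$ by \eqref{eq:derivatives}. The third contributes $-\ip{u_1}{a_1}-\ip{u_2}{a_2}$.
\end{proof}

\section{Monge--Amp\`ere integrals}\label{sec:ma}

Here we study two integrals of regular functions. The first turns out to be constant and the second monotone. In both proofs we differentiate along a segment of regular functions and integrate by parts once. These steps are justified because the Hessians are bounded, the gradients grow at most linearly, and the exponential weights have Gaussian decay, all uniformly along the segment. Third derivatives occur only in sums that vanish identically.

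Identify $(a_1,a_2)\in(\R^n)^2$ with $w=a_1+ia_2\in\C^n$, keeping the real inner product. For a smooth real function $\Phi$ on $\C^n$ put
$$h(\Phi)=\Phi_{11}+\Phi_{22}+i(\Phi_{21}-\Phi_{12}).$$
The entries of this matrix are $h_{jk}=\delta_j\bar\delta_k\Phi$, where $\delta_j=\partial_{j1}+i\partial_{j2}$ and $\bar\delta_k=\partial_{k1}-i\partial_{k2}$. It is positive definite when $\Phi$ is regular.

\begin{lemma}\label{lem:complex}
Let $\Phi$ be regular on $\C^n$, with $\Phi(\zeta w)=\Phi(w)$ for all complex $\zeta$ of modulus one. Then
$$\int_{\C^n}e^{-\ip w{\nabla\Phi}}\det h(\Phi)\,dw=(2\pi)^n .$$
\end{lemma}

\begin{proof}
The formula holds for $\abs w^2/4$. Join this function to the given one by a segment with direction $\varphi$. Let $\Phi$ now be any point of the segment, and write $\mu=\ip w{\nabla\Phi}$, $h=h(\Phi)$ and $T=(\det h)h^{-1}$.

Since $\delta_jh_{lm}=\delta_lh_{jm}$, exchanging $j$ and $l$ shows that
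$$\sum_j\delta_jT_{kj}=\det h\sum_{j,l,m}\bigl((h^{-1})_{kj}(h^{-1})_{ml}-(h^{-1})_{kl}(h^{-1})_{mj}\bigr)\delta_jh_{lm}=0.$$
The symmetry of $\Phi$ gives $\sum_kw_k\bar\delta_k\Phi=\mu$, and likewise $\sum_kw_k\bar\delta_k\varphi=\ip w{\nabla\varphi}$. As $\delta_jw_k=0$, it follows that $\sum_kh_{jk}w_k=\delta_j\mu$, that is, $\sum_jT_{kj}\delta_j\mu=w_k\det h$.

The derivative of $\det h$ along the segment is $\sum T_{kj}\delta_j\bar\delta_k\varphi$. Integrating by parts,
$$\int e^{-\mu}\sum_{j,k}T_{kj}\delta_j\bar\delta_k\varphi
=\int e^{-\mu}\sum_{j,k}T_{kj}(\delta_j\mu)(\bar\delta_k\varphi)
=\int e^{-\mu}\ip w{\nabla\varphi}\det h .$$
This cancels the term coming from the derivative of $e^{-\mu}$. So the integral is constant along the segment.
\end{proof}

\begin{lemma}\label{lem:quaternionic}
Let $F_0\le F_1$ be regular invariant functions on $(\R^n)^3$. Then
$$\int e^{-\widehat F_0}J(F_0)\,da\ge\int e^{-\widehat F_1}J(F_1)\,da .$$
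\end{lemma}

\begin{proof}
Put $\varphi=F_1-F_0$ and $F=F_0+t\varphi$ for $0\le t\le1$. Write $H=H(F)$, $J=J(F)$ and $T=JH^{-1}$. Let
$$\mathcal D_j=\sum_\alpha\sigma_\alpha\partial_{j\alpha},\qquad Z_k=\sum_\alpha a_{k\alpha}\sigma_\alpha .$$
We regard $H$ and $T$ as $n\times n$ arrays of $2\times2$ blocks, so that $H_{jk}=\mathcal D_j\mathcal D_kF$. The proof has three steps. We show that $T$ is divergence free, we use the invariance to compute $T\mathcal D\widehat F$, and we differentiate in $t$.

For the first step, we claim that
\begin{equation}\label{eq:divfree}
\sum_{j,\alpha}(\partial_{j\alpha}T_{kj})\sigma_\alpha=0 .
\end{equation}
Index rows and columns by pairs $A=(j,p)$ with $p\in\{1,2\}$, and let $D_A^r$ be the $(p,r)$ entry of $\mathcal D_j$. These are commuting first order operators. Let $M$ be the matrix with blocks $H_{jk}\Omega$. By \eqref{eq:pauli} these blocks equal $-\mathcal D_j\Omega\mathcal D_k^TF$, so
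$$M_{AB}=(D_A^2D_B^1-D_A^1D_B^2)F .$$
Thus $M$ and $N=M^{-1}$ are antisymmetric, and $\det M=J^2$. Fix $r$ and write $D_A=D_A^r$. The formula for $M$ gives
$$D_AM_{PS}+D_PM_{SA}+D_SM_{AP}=0 .$$
Consequently
\begin{align*}
\sum_AD_A(JN_{BA})
&=J\sum_{A,P,S}\Bigl(\tfrac12N_{BA}N_{SP}-N_{BP}N_{SA}\Bigr)D_AM_{PS}\\
&=\frac J2\sum_{A,P,S}N_{BA}N_{SP}\bigl(D_AM_{PS}+D_PM_{SA}+D_SM_{AP}\bigr)=0 .
\end{align*}
To reach the second line, we exchanged $A$ and $P$ in the second term and then antisymmetrized it in $P$ and $S$. Since $T$ is obtained from $JN$ by left multiplication by a constant matrix, we get $\sum_AD_A^rT_{BA}=0$ for all $B$ and $r$. This is \eqref{eq:divfree}.

For the second step, the invariance of $F$ implies that $\sum_ka_{k\beta}\partial_{k\alpha}F$ is symmetric in $\alpha$ and $\beta$. Hence $\sum_k(\mathcal D_kF)Z_k=\ip a{\nabla F}I$. Applying $\mathcal D_j$, we find
$$\sum_kH_{jk}Z_k+\sum_\alpha\sigma_\alpha(\mathcal D_jF)\sigma_\alpha=\mathcal D_j\ip a{\nabla F}.$$
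The second sum is $-\mathcal D_jF$ by \eqref{eq:pauli}. So $\sum_kH_{jk}Z_k=\mathcal D_j\widehat F$, or equivalently
\begin{equation}\label{eq:euler}
\sum_jT_{kj}\mathcal D_j\widehat F=JZ_k .
\end{equation}

For the third step, note that $\partial_tJ=\frac12\sum_{j,k}\tr(T_{kj}\mathcal D_j\mathcal D_k\varphi)$. Integrating by parts and using \eqref{eq:divfree} and \eqref{eq:euler},
\begin{align*}
\int e^{-\widehat F}\partial_tJ
&=\frac12\int e^{-\widehat F}\sum_{j,k}\tr\bigl(T_{kj}(\mathcal D_j\widehat F)(\mathcal D_k\varphi)\bigr)\\
&=\frac12\int e^{-\widehat F}J\sum_k\tr(Z_k\mathcal D_k\varphi)
=\int e^{-\widehat F}J\,\ip a{\nabla\varphi}.
\end{align*}
Since $\partial_t\widehat F=\varphi+\ip a{\nabla\varphi}$, we conclude that
$$\frac d{dt}\int e^{-\widehat F}J\,da=-\int\varphi\,e^{-\widehat F}J\,da\le0 .\qedhere$$
\end{proof}

\section{Comparing volumes}\label{sec:compare}

We now show that $\Psi_V$ determines the integral of $e^{-V}$, and that it does so monotonically.

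\begin{theorem}\label{thm:formula}
For every regular function $V$ on $\R^n$,
$$\int_{\R^n}e^{-V}dx=(2\pi)^{-n}\int_{(\R^n)^3}e^{-\widehat\Psi_V}J(\Psi_V)\,da .$$
\end{theorem}

\begin{proof}
We replace the variable $a_3$ by the north pole $x=X(a)+a_3$, and keep $w=(a_1,a_2)$. By \eqref{eq:derivatives},
\begin{equation}\label{eq:jacobian}
\frac{\partial x}{\partial a_3}=Q_0^{-1}(Q_0-Q_3).
\end{equation}
The matrices $Q_0$ and $Q_0-Q_3=\E(1-\omega_3)Q$ lie between $cI$ and $CI$, and $Q_1,Q_2$ are bounded. So the derivative of $(w,a_3)\mapsto(w,x)$ has a uniformly bounded inverse. By Hadamard's global inverse function theorem, this map is a diffeomorphism of $\R^{3n}$.

Fix $x$, and regard the vector $u=(u_1,u_2)$ of \eqref{eq:xu} as a function of $w$. We have
$$x(\omega)=x-(1-\omega_3)a_3+\omega_1a_1+\omega_2a_2.$$
Thus the derivative of $x(\omega)$ in a direction $b=(b_1,b_2)$ has the form
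$$z(\omega)=(1-\omega_3)\xi+\omega_1b_1+\omega_2b_2 .$$
Differentiating \eqref{eq:balance} gives $(Q_0-Q_3)\xi+Q_1b_1+Q_2b_2=0$. The derivative of $u_\alpha$ is $\E[\omega_\alpha Qz/(1-\omega_3)]$, and hence
\begin{equation}\label{eq:du}
\frac{\partial u_\alpha}{\partial a_\beta}=\E\,\frac{\omega_\alpha\omega_\beta}{1-\omega_3}Q-Q_\alpha(Q_0-Q_3)^{-1}Q_\beta\qquad(\alpha,\beta=1,2).
\end{equation}
These blocks form a symmetric matrix of order $2n$. Its quadratic form at $b$ is the minimum over $\xi$ of $\E[\ip{Qz}z/(1-\omega_3)]$. Since $\E[\abs z^2/(1-\omega_3)]=\abs\xi^2+\abs b^2/2$, this minimum lies between $c\abs b^2/2$ and $C\abs b^2/2$. Therefore $u=\nabla\Phi_x$ for a regular function $\Phi_x$ on $\C^n$.

A rotation of $S^2$ about its vertical axis leaves $X(a)$ and $a_3$ unchanged, and it multiplies $a_1+ia_2$ and $u_1+iu_2$ by the same complex number $\zeta$ of modulus one. So $\Phi_x(\zeta w)-\Phi_x(w)$ has zero gradient. It vanishes at $w=0$, and hence $\Phi_x$ satisfies the hypothesis of Lemma \ref{lem:complex}.

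As $(\omega_1^2+\omega_2^2)/(1-\omega_3)=1+\omega_3$, formula \eqref{eq:du} gives
$$h(\Phi_x)=Q_0+Q_3-(Q_1+iQ_2)(Q_0-Q_3)^{-1}(Q_1-iQ_2).$$
By Lemma \ref{lem:det} and \eqref{eq:jacobian}, $J(\Psi_V)\,da=\det h(\Phi_x)\,dw\,dx$. By Lemma \ref{lem:pole}, $\widehat\Psi_V=V(x)+\ip w{\nabla\Phi_x}$. Therefore
$$\int e^{-\widehat\Psi_V}J(\Psi_V)\,da=\int_{\R^n}e^{-V(x)}\int_{\C^n}e^{-\ip w{\nabla\Phi_x}}\det h(\Phi_x)\,dw\,dx,$$
and the inner integral is $(2\pi)^n$ by Lemma \ref{lem:complex}.
\end{proof}

Applying Lemma \ref{lem:quaternionic} to $\Psi_V$ and $\Psi_W$, we obtain the comparison principle.

\begin{theorem}\label{thm:compare}
Let $V$ and $W$ be regular functions on $\R^n$. If $\Psi_V\le\Psi_W$, then
$$\int_{\R^n}e^{-V}\ge\int_{\R^n}e^{-W}.$$
\end{theorem}

This is the form that we shall apply. For completeness, we also derive the form for bodies announced in the introduction.

\begin{theorem}\label{thm:bodies}
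Let $K,L\subset\R^n$ be convex bodies. If every ellipsoid of dimension at most three contained in $L$ has a translate contained in $K$, then $\vol K\ge\vol L$.
\end{theorem}

\begin{proof}
We may assume that the origin is interior to both bodies. Fix $\varepsilon>0$. For a convex body $M$ with the origin in its interior, let $f_M$ be the convolution of $\dist(\cdot,(1+\varepsilon)M)^2$ with a smooth even probability density supported in $\varepsilon M$. This function is smooth and convex, has bounded Hessian and vanishes on $M$. By Jensen's inequality, it is at least $\dist(\cdot,(1+\varepsilon)M)^2$.

Let $K'=(1+2\varepsilon)K$, and let $q$ be a positive multiple of $\abs x^2$ with $q\le\varepsilon$ on $K'\cup L$. For $k,m>0$, the functions
$$V=kf_{K'}+q,\qquad W=mf_L+q+\varepsilon$$
are regular. We claim that, for fixed $k$, we have $\Psi_V\le\Psi_W$ when $m$ is large.

Let $\mathcal E$ be the set of those $a$ for which $aS^2$ has a translate in $L$. It is a convex body with the origin in its interior. If $a\in(1+2\varepsilon)\mathcal E$, then $aS^2$ has a translate in $K'$, so $\Psi_V(a)\le\varepsilon\le\Psi_W(a)$.

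Next consider $g(a)=\min_X\E f_L(X+a\omega)$. This function is convex, hence continuous, and it is positive outside $(1+\varepsilon)\mathcal E$. If $(1+\varepsilon)L\subset B(0,R)$, then pairing $\omega$ with $-\omega$ gives
$$g(a)\ge\tfrac12\,\E(\abs{a\omega}-R)_+^2\ge\abs a^2/12-R^2/2 .$$
So outside $(1+2\varepsilon)\mathcal E$, the function $g$ is bounded below by a positive multiple of $1+\abs a^2$. Since $\Psi_W\ge mg$ and $\Psi_V$ grows at most quadratically, the claim follows.

By Theorem \ref{thm:compare}, $\int e^{-V}\ge\int e^{-W}\ge e^{-2\varepsilon}\vol L$. Letting $k\to\infty$ gives $\vol((1+\varepsilon)K')\ge e^{-2\varepsilon}\vol L$. Finally let $\varepsilon\to0$.
\end{proof}

\section{Intersections of balls}\label{sec:ballpoly}

Throughout this section, $Y\subset\R^n$ is a nonempty set of diameter at most $2$, and
$$d(x)=\sup_{y\in Y}\abs{x-y}.$$
The sublevel sets of $d$ are the intersections $\bigcap_{y\in Y}B(y,R)$, which are ball polyhedra when $Y$ is finite. We shall use Theorem \ref{thm:compare} to compare $d^2$ with a quadratic function. This reduces a question in dimension $n$ to one about spherical harmonics on $S^2$.

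Let $y$ be a random point of $Y$, depending in any way on $\omega$. Expand $\E[y\mid\omega]=\sum_{l\ge0}y_l(\omega)$, where the coordinates of $y_l$ are spherical harmonics of degree $l$. Thus $y_0=\E y$, and $y_1$ is linear in $\omega$.

\begin{lemma}\label{lem:moment}
We have
$$\frac{81}{41}\,\E\abs{y_1}^2+\E\abs{y-y_0-y_1}^2\le\frac{12}5 .$$
\end{lemma}

\begin{proof}
Let $P_l$ be the Legendre polynomial of degree $l$, with $P_l(1)=1$, and let $\lambda_l$ be its mean over the interval $[-0.928,-0.365]$. Then $\lambda_0=1$ and $\lambda_1=-0.6465$. We first show that
\begin{equation}\label{eq:lambda}
\lambda_l\le1/6\qquad\text{for all }l\ge2 .
\end{equation}
Put $I_l(t)=(1-t^2)P_l'(t)/(l(l+1))$. Legendre's equation says that $I_l'=-P_l$, so
$$\lambda_l=(-1)^l\,\frac{I_l(0.365)-I_l(0.928)}{0.563}.$$
For $2\le l\le6$ the values are as follows, rounded to the last digit shown.
$$\begin{array}{c|c|r|r|r}
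l&I_l(t)/(1-t^2)&I_l(0.365)&I_l(0.928)&\lambda_l\\\hline
2&t/2&0.15819&0.06441&0.16656\\
3&(5t^2-1)/8&-0.03617&0.05736&0.16614\\
4&(7t^3-3t)/8&-0.08176&0.04876&-0.2318\\
5&(21t^4-14t^2+1)/16&-0.02668&0.03920&0.1170\\
6&(33t^5-30t^3+5t)/16&0.03142&0.02930&0.0038
\end{array}$$
For larger $l$, observe that $I_l^2+(1-t^2)P_l^2/(l(l+1))$ has derivative $-2tP_l^2/(l(l+1))$, so it is largest at $t=0$. Since $P_l'(0)=lP_{l-1}(0)$, we get on $[-1,1]$
$$\abs{I_l}\le\frac{\abs{P_{l-1}(0)}}{l+1}\quad(l\text{ odd}),\qquad
\abs{I_l}\le\frac{\abs{P_l(0)}}{\sqrt{l(l+1)}}\quad(l\text{ even}).$$
Now $\abs{P_{2k}(0)}=4^{-k}\binom{2k}k\le5/16$ for $k\ge3$. Hence for $l\ge7$ we have $\abs{I_l}\le5/128$ and $\abs{\lambda_l}<0.14$. This proves \eqref{eq:lambda}.

Choose a rotation invariant random pair $(\omega,\omega')$ of points of $S^2$ whose inner product is uniform on $[-0.928,-0.365]$. Given this pair, draw $y$ and $y'$ independently from the conditional laws attached to $\omega$ and $\omega'$. By the Funk--Hecke formula, $\E\ip y{y'}=\sum_l\lambda_l\E\abs{y_l}^2$. Write $v=\E\abs{y-\E[y\mid\omega]}^2$. As $\abs{y-y'}\le2$, we obtain from \eqref{eq:lambda}
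$$2\ge\tfrac12\E\abs{y-y'}^2=v+\sum_{l\ge1}(1-\lambda_l)\E\abs{y_l}^2
\ge1.6465\,\E\abs{y_1}^2+\frac56\Bigl(v+\sum_{l\ge2}\E\abs{y_l}^2\Bigr).$$
The last bracket is $\E\abs{y-y_0-y_1}^2$. Multiply by $6/5$ and note that $\frac65\cdot1.6465=1.9758>81/41$.
\end{proof}

\begin{theorem}\label{thm:laplace}
For every $\theta>0$,
$$\int_{\R^n}e^{-\theta d(x)^2}dx\ge\int_{\R^n}\exp\Bigl(-\theta\Bigl(\frac{12}5+\frac{81}{40}\abs x^2\Bigr)\Bigr)dx .$$
\end{theorem}

\begin{proof}
Suppose first that $Y$ is finite. For $\tau>0$ put
$$V(x)=\tau\log\sum_{y\in Y}e^{\abs{x-y}^2/\tau},$$
and let $p_x$ be the probability on $Y$ proportional to $e^{\abs{x-y}^2/\tau}$. Then $\nabla V(x)=2\sum_yp_x(y)(x-y)$, and $D^2V(x)$ is $2I$ plus $4/\tau$ times the covariance matrix of $p_x$. So $V$ is regular. Since the entropy of $p_x$ is at most $\log\abs Y$,
$$d(x)^2\le V(x)\le\sum_yp_x(y)\abs{x-y}^2+\tau\log\abs Y .$$

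Fix $a$, let $x(\omega)=X(a)+a\omega$ be the balanced ellipsoid, and draw $y$ from $p_{x(\omega)}$. Condition \eqref{eq:balance} says that $X(a)=y_0$. The remainder $y-y_0-y_1$ is orthogonal to all affine functions of $\omega$, and therefore
$$\Psi_V(a)-\tau\log\abs Y\le\E\abs{y_0+a\omega-y}^2=\E\abs{a\omega-y_1}^2+\E\abs{y-y_0-y_1}^2 .$$
Because $\frac{40}{81}+\frac{41}{81}=1$, we have $\abs{a\omega-y_1}^2\le\frac{81}{40}\abs{a\omega}^2+\frac{81}{41}\abs{y_1}^2$. Lemma \ref{lem:moment} now gives
$$\Psi_V(a)\le\tau\log\abs Y+\frac{12}5+\frac{81}{40}\,\E\abs{a\omega}^2=\Psi_W(a),$$
where $W(x)=\tau\log\abs Y+\frac{12}5+\frac{81}{40}\abs x^2$. By Theorem \ref{thm:compare}, applied to $\theta V$ and $\theta W$,
$$\int e^{-\theta d^2}\ge\int e^{-\theta V}\ge\int e^{-\theta W}.$$
Letting $\tau\to0$ settles the finite case. For general $Y$, take an increasing sequence of finite subsets whose union is dense in $Y$, and use dominated convergence.
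\end{proof}

\section{The volume of constant width bodies}\label{sec:width}

It remains to pass from the integrals in Theorem \ref{thm:laplace} to a single sublevel set of $d$.

\begin{lemma}\label{lem:level}
Let $U\colon\R^n\to\R$ be a convex function which tends to $+\infty$ at infinity and has $\min U<0$. Suppose that, for some $r>0$, we have $\int e^{-\theta U}\ge\int e^{-\theta\abs x^2/r^2}$ for all $\theta>0$. Then
$$\vol\{U\le1\}\ge2^{-1/2}r^n\vol B^n .$$
\end{lemma}

\begin{proof}
Let $f(t)=(\vol\{U\le t\})^{1/n}$. By the Brunn--Minkowski inequality, $f$ is concave on $[\min U,\infty)$. Let $p+qt$ be a supporting line at $t=1$. Then $p\ge f(0)>0$, and $q>0$ because $f$ is unbounded. Moreover $f(t)\le(p+qt)_+$ for all real $t$. Hence
$$r^n\vol B^n\,\Gamma\Bigl(\frac n2+1\Bigr)\theta^{-n/2}\le\int e^{-\theta U}=\theta\int_\R f(t)^ne^{-\theta t}\,dt\le n!\,\Bigl(\frac q\theta\Bigr)^ne^{\theta p/q}.$$
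Take $\theta=nq/(2p)$ and use $4pq\le(p+q)^2=f(1)^2$. This gives
$$r^n\vol B^n\,\Gamma\Bigl(\frac n2+1\Bigr)\le n!\Bigl(\frac{2epq}n\Bigr)^{n/2}\le n!\Bigl(\frac e{2n}\Bigr)^{n/2}f(1)^n .$$
In Stirling's formula $\Gamma(z+1)=\sqrt{2\pi z}\,(z/e)^ze^{\eta(z)}$, the remainder $\eta$ is decreasing. So
$$\frac{\Gamma(n/2+1)}{n!}\Bigl(\frac{2n}e\Bigr)^{n/2}=2^{-1/2}e^{\eta(n/2)-\eta(n)}\ge2^{-1/2}.\qedhere$$
\end{proof}

Let $Y$ and $d$ be as in Section \ref{sec:ballpoly}, let $R>\sqrt{12/5}$, and put
$$U=\frac{d^2-12/5}{R^2-12/5}.$$
By Jung's theorem $\min d^2<2$, so $\min U<0$. By Theorem \ref{thm:laplace}, the hypothesis of Lemma \ref{lem:level} holds with $r^2=\frac{40}{81}(R^2-\frac{12}5)$. For $R=2$ this is $64/81$, and if $Y$ is a body of constant width $2$, then $\{U\le1\}=Y$. We have arrived at our main result.

\begin{theorem}\label{thm:main}
Every body $K\subset\R^n$ of constant width $2$ satisfies
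$$\vol K\ge\frac1{\sqrt2}\Bigl(\frac89\Bigr)^n\vol B^n .$$
More generally, if $Y\subset\R^n$ has diameter at most $2$ and $R>\sqrt{12/5}$, then
$$\vol\bigcap_{y\in Y}B(y,R)\ge\frac1{\sqrt2}\Bigl(\frac{40R^2-96}{81}\Bigr)^{n/2}\vol B^n .$$
\end{theorem}

The first inequality improves on Schramm's for every $n\ge5$. Orthogonal projections of $K$ also have constant width $2$. So by Kubota's formula, the $k$-th intrinsic volume of $K$ is at least $2^{-1/2}(8/9)^k$ times that of $B^n$.

We finish by showing that no sharpening of the constants in Section \ref{sec:ballpoly} can close the remaining gap. The polynomial $\frac{25}{64}(1+t)(t+\frac35)^2$ is nonnegative on $[-1,1]$, equals $2$ at $t=1$, and has positive Legendre coefficients, the first two being $\frac{41}{96}$ and $\frac{27}{32}$. By the addition theorem, its value at $t=\ip\omega{\omega'}$ is $\ip{y(\omega)}{y(\omega')}$ for a map $y\colon S^2\to\R^{16}$, whose image $Y$ has diameter $2$. Let $a\omega$ be the negative multiple of $y_1$ with $\E\abs{a\omega}^2=0.89^2$. Then for every $X$,
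$$\E\,d(X+a\omega)^2\ge\E\abs{X+a\omega-y(\omega)}^2\ge0.89^2+1.78\sqrt{\tfrac{27}{32}}+2-\tfrac{41}{96}>4 .$$
So a bound of the form $\min_X\E\,d(X+a\omega)^2\le c_0+c_1\abs a^2$, valid for all $Y$ and all $a$, cannot yield the constant $0.89$. Whether $r_n$ tends to $0.8907\ldots$ remains open.

\end{document}
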